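\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\FA}{\F\langle\underline{x}\rangle}
\newcommand{\FS}{\mathcal{F}}
\newcommand{\Ok}{\mathcal{O}_k}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\X}{\underline{X}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ncrank}{ncrank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mdeg}{mdeg}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}

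\title{On Identity Testing and Elimination of Divisions for Noncommutative Rational Circuits of Polynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hrube\v{s} and Wigderson \cite{HW15} showed that identity testing and elimination of divisions for noncommutative circuits both depend on finding small matrices at which a circuit is defined. For rational \emph{formulas}, matrices of linear dimension suffice \cite{DM17}. Applied to \emph{circuits}, that bound becomes exponential. We show that the dimension is controlled by degree alone, whatever the size of the circuit and however deeply its inverses are nested. Our results are the following.
\begin{itemize}
\item A nonzero noncommutative rational function of degree $d$ takes an invertible value on $k\times k$ matrices for every $k>d$. The degree can be replaced by the order of vanishing at a scalar point. The bound is optimal up to a factor of two.
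\item Identity testing for rational circuits whose gates have polynomial degree is in randomized polynomial time, in the black-box model and for arbitrary inversion height. The same holds for the noncommutative rank of a matrix whose entries are given by such circuits.
\item Divisions can be removed from such circuits at polynomial cost when the output is a polynomial. This is a noncommutative form of Strassen's theorem.
\item Rational r-skewed circuits are exponentially more succinct than linear pencils. This answers a question of \cite{ACGMR22} in the negative.
\end{itemize}
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{rational circuit} computes with noncommuting variables $\underline{x}=(x_1,\ldots,x_n)$ and constants from a field $\F$, using addition, multiplication and inverse gates. Its gates take values in the \emph{free skew field} $\FS$ of Amitsur and Cohn \cite{Ami66,Cohn95}, whose elements are the noncommutative rational functions. We always assume that no inverse gate receives the zero function. The \emph{size} of a circuit is its number of gates, and its \emph{inversion height} is the largest number of inverse gates on a path.

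Two facts about commutative circuits with division are classical. They can be tested for zero by evaluation at a random point, and their divisions can be removed at polynomial cost when the output is a polynomial of low degree \cite{Str73}. Both rest on having a point at which no denominator vanishes. In the noncommutative setting the point must be a tuple of matrices, and it is not clear how large these matrices have to be. For example, $(x_1x_2-x_2x_1)^{-1}$ is defined at no scalar point. Hrube\v{s} and Wigderson \cite{HW15} showed that a polynomial bound on the dimension would give both an efficient algorithm for \emph{rational identity testing} (RIT) and an efficient elimination of divisions.

For formulas the picture is now clear. A rational formula has a linear pencil representation of linear size \cite{HW15}, and an invertible pencil of size $N$ is invertible on matrices of dimension $N$ \cite{DM17}. There are deterministic polynomial-time white-box algorithms \cite{GGOW20,IQS18}. There are also explicit hitting sets, of quasipolynomial size \cite{ACM24} and, over $\Q$, of polynomial size \cite{OAI26}.

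Much less is known for circuits. Bogdanov and Wee \cite{BW05} used the Amitsur--Levitzki theorem \cite{AL50} to test \emph{division-free} circuits of polynomial degree in randomized polynomial time. Arvind, Joglekar, Mukhopadhyay and Raja \cite{AJMR17} did the same for division-free circuits computing polynomials with at most exponentially many monomials. Arvind, Chatterjee, Ghosal, Mukhopadhyay and Ramya \cite{ACGMR22} pointed out that no subexponential randomized algorithm was known for rational circuits.

The two standard methods fail even when every gate has small degree. Passing to a linear pencil is too expensive, because a linear-size circuit of linear degree can require exponential-size branching programs \cite{Ni91}. Expanding around a point that works for the previous level of inverses, as in \cite{ACGMR22}, multiplies the dimension at every level. In this paper we give a dimension bound that depends on neither the pencil size nor the inversion height.\begin{remark}\label{rem:scope}
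Our results fall short of the unrestricted problems. We do not prove a polynomial dimension bound for circuits whose gates may have exponential degree, although Theorem~\ref{thm:circuit} does cover some of them. Nor do we settle the conjecture of Bogdanov and Wee on the branching program size of matrix identities \cite{BW05}. No conjecture is assumed anywhere in the paper.
\end{remark}

\subsection{A dimension bound in terms of degree}

Throughout, $\F$ is an infinite field. (A finite field can be replaced by its algebraic closure.) Let $\X^{(k)}=(X_1,\ldots,X_n)$ be a tuple of generic $k\times k$ matrices, whose entries are distinct commuting variables. For a square matrix $M$ over $\FA$ we write
\[
\Delta_k(M)=\det M(\X^{(k)}).
\]
The matrix $M$ is \emph{full} if it is invertible over $\FS$. This happens exactly when $\Delta_k(M)\neq0$ for some $k$.

A commutative rational function has degree at most $d$ if it is a quotient of two polynomials of degree at most $d$. In the free skew field, numerators and denominators are matrices \cite{Cohn95}, so we first assign a degree to a matrix.

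\begin{definition}\label{def:matrix}
For a matrix $N$ over $\FA$, let $\mdeg N$ be the least real $d\geq0$ such that, for every $k$, all minors of $N(\X^{(k)})$ have degree at most $dk$.

For a full matrix $M$, let $\ord M$ be the infimum of $\mu/k$, taken over all $k$ with $\Delta_k(M)\ne0$ and all $a\in\F^n$, where $\mu$ is the multiplicity of $\Delta_k(M)$ at the scalar tuple $(a_1I,\ldots,a_nI)$.
\end{definition}

Clearly $\ord M\leq\mdeg M$. The empty matrix is full and has order $0$.

\begin{definition}\label{def:function}
A \emph{display} of $\rr\in\FS$ is a square matrix
\[
N=\begin{pmatrix}M&b\\c&e\end{pmatrix}
\]
over $\FA$ such that $e$ is a single entry, $M$ is full (possibly empty), and $\rr=e-cM^{-1}b$. The function $\rr$ has \emph{degree at most $d$} if it has a display with $\mdeg N\le d$. A nonzero $\rr$ has \emph{order at most $\omega$} if it has a display with $\ord M\le\omega$ and $\ord N\leq\omega$. It is \emph{$\omega$-smooth} if it is a product of any number of functions of order at most $\omega$.
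\end{definition}

No bound is placed on the size of a display, and our algorithms are never given one. A polynomial has degree at most its usual degree. A function with a linear pencil of size $w$ has degree at most $w$. Degrees are subadditive under sums and products and do not grow under inversion (Lemma~\ref{lem:closure}).

Hence the circuits whose gates have polynomial degree include the following:
\begin{itemize}
\item rational formulas and algebraic branching programs (ABPs);
\item division-free circuits of polynomial formal degree;
\item rational formulas whose leaves are such circuits;
\item Gaussian elimination on a matrix with entries of any of these kinds.
\end{itemize}
A nonzero function of degree at most $d$ is $d$-smooth. Smoothness also allows exponential degree. For instance, $(x_1x_2-x_2x_1)^{2^s}$ is $2$-smooth, and every polynomial that is nonzero at some scalar point is $0$-smooth.

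\begin{theorem}\label{thm:matrix}
Let $M$ be a full matrix over $\FA$. Then $\Delta_k(M)\neq0$ for every integer $k>\ord M$. In particular this holds for every $k>\mdeg M$.
\end{theorem}

For a linear pencil of size $N$ this gives invertibility for $k>N$, essentially the bound of Derksen and Makam \cite{DM17}. For a $1\times1$ matrix it gives, up to a factor of two, the lower bound in the Amitsur--Levitzki theorem. Call a rational circuit \emph{$\omega$-smooth} if the input of each of its inverse gates is an $\omega$-smooth function.

\begin{theorem}\label{thm:circuit}
Let $C$ be an $\omega$-smooth rational circuit and let $k>\omega$. Then $C$ is defined at $\X^{(k)}$. If the output of $C$ is also $\omega$-smooth, then $C(\X^{(k)})$ is invertible.
\end{theorem}

The threshold cannot be lowered below $\omega/2$. Moreover, polynomially large dimension is necessary even for small circuits of small degree (Proposition~\ref{prop:tight}).

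\subsubsection{Proof Sketch}

We start from a very large dimension in which $M$ is invertible, and remove one dimension at a time. Suppose that $\Delta_{k+1}(M)$ has a monomial of degree at most $d(k+1)$. For some row index, this monomial involves that row of the generic matrices at most $d$ times. Scale that row by a parameter $t$. The determinant then vanishes to order at most $d$ at $t=0$, so the corank at $t=0$ is at most $d$.

At $t=0$ the matrices are block triangular with a generic $k\times k$ corner. Hence $M(\X^{(k)})$ has corank at most $d$. This corank is a multiple of $k$ by a theorem of Amitsur, so it is zero when $k>d$.

The plan of deleting one dimension and then rounding the rank comes from \cite{DM17,IQS18}, where the loss of rank is bounded by the size of a pencil. The new point is that the loss is bounded by the degree of the determinant, which can be exponentially smaller.

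To pass from degree to order, we degenerate $M$ to a full pencil all of whose determinants are homogeneous of the lowest possible degree. This step uses the row and column scalings that Hirai \cite{Hir19} employed to compute degrees of Dieudonn\'e determinants.

Theorem~\ref{thm:matrix} applies to each gate of a circuit separately, through a display of the function at that gate. It does not look at how the gate was computed, so nothing accumulates along nested inverses.

\subsection{Identity testing and noncommutative rank}

\begin{theorem}\label{thm:rit}
Let $C$ be an $\omega$-smooth rational circuit of size $s$ whose output is either zero or $\omega$-smooth. One evaluation of $C$ at random matrices of dimension $\lfloor\omega\rfloor+1$ decides whether the output is zero, with one-sided error at most $1/3$. The evaluation uses $\poly(s,\omega)$ field operations.

Moreover, the problem reduces in deterministic $\poly(s,\omega)$ time to identity testing of a commutative division-free circuit. In particular, RIT over $\Q$ for circuits whose gates have polynomial degree is in $\mathsf{coRP}$.
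\end{theorem}

This extends the theorem of Bogdanov and Wee from division-free circuits to circuits with arbitrarily nested inverses. It was shown in \cite{ACGMR22} that the noncommutative rank of a matrix can be computed efficiently when its entries have small linear pencils. With randomness, small degree is enough.

\begin{theorem}\label{thm:rank}
Let $G$ be an $m\times m$ matrix over $\FS$. Suppose its entries are computed by rational circuits of size at most $s$ in which every gate has degree at most $d$. Then for every $k>m^2d$,
\[
\rank G(\X^{(k)})=k\cdot\ncrank(G).
\]
Consequently $\ncrank(G)$, and a matrix tuple attaining it, can be found by a randomized black-box algorithm using $\poly(m,s,d)$ field operations.
\end{theorem}

\subsubsection{Proof Sketch}

Theorem~\ref{thm:rit} follows from Theorem~\ref{thm:circuit} by clearing denominators. For Theorem~\ref{thm:rank}, we assemble displays of the entries into one polynomial matrix, following the pencil construction of \cite{ACGMR22}. The assembled matrix may be enormous, but its degree is at most $m^2d$, and it is used only in the analysis.

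\subsection{Elimination of divisions}

\begin{theorem}\label{thm:division}
Suppose an $\omega$-smooth rational circuit of size $s$ computes a polynomial $f\in\FA$ of degree at most $d$, where $d\ge1$. Then $f$ has a division-free circuit of size $O(sd^2(\omega+1)^3)$.
\end{theorem}

Thus inverse gates do not enlarge the class of polynomials computed by noncommutative circuits of polynomial size and polynomial degree. Raz \cite{Raz26} proved that division-free noncommutative circuits for the $m\times m$ permanent or determinant have size $2^{\Omega(m)}$, over every field. Theorem~\ref{thm:division} immediately gives the following.

\begin{corollary}
If an $\omega$-smooth rational circuit of size $s$ computes the noncommutative $m\times m$ permanent or determinant, then $s+\omega\geq2^{\Omega(m)}$.
\end{corollary}

\subsubsection{Proof Sketch}

Theorem~\ref{thm:circuit} supplies a small matrix point $\underline{p}$ at which the circuit is defined. We expand every gate as a power series along the line from $\underline{p}$ to $\underline{x}$ and keep $d+1$ terms. This is Strassen's method in the matrix form introduced in \cite{HW15}.

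\subsection{Linear pencils and r-skewed circuits}

In \cite{ACGMR22}, a \emph{rational r-skewed circuit} is defined inductively as $f(\underline{x},g_1^{-1},\ldots,g_m^{-1})$. Here $f$ is an ABP, and the $g_i$ are rational r-skewed circuits of smaller inversion height, which may share gates. The circuit is \emph{inversely disjoint} if at every level the circuits for the $g_i$ are disjoint. That paper asks whether all rational r-skewed circuits have linear pencils of polynomial size. Degree considerations show that they do not.

\begin{theorem}\label{thm:pencil}
Every rational circuit of size $s$ can be simulated by a rational r-skewed circuit of size $O(s)$. There is an inversely disjoint rational r-skewed circuit of size $O(s)$ whose output has no linear pencil representation of size less than $2^s$.
\end{theorem}

The example reads each inverse twice. It shows that the $O(s^2)$ bound on pencil size, stated for inversely disjoint circuits in the arXiv version of \cite{ACGMR22}, needs an additional restriction on how often an inverse is read. We do not use that bound.

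\subsection*{Organization}
Section~\ref{sec:prelim} collects the background and the basic properties of degree. Theorems~\ref{thm:matrix} and~\ref{thm:circuit} are proved in Section~\ref{sec:dimension}, and Theorems~\ref{thm:rit} and~\ref{thm:rank} in Section~\ref{sec:algorithms}. Section~\ref{sec:division} proves Theorem~\ref{thm:division}, and Section~\ref{sec:pencil} proves Theorem~\ref{thm:pencil}. Open questions are listed in Section~\ref{sec:open}.

\section{Preliminaries}\label{sec:prelim}

Addition and multiplication gates have fan-in two. A circuit is \emph{defined} at a matrix tuple if every inverse gate receives an invertible matrix. We write $\F(\X)$ for the field generated by the entries of the generic matrices in use. The noncommutative rank $\ncrank(G)$ is the rank of $G$ over $\FS$. Over any skew field, the rank of a matrix is the largest size of an invertible square submatrix.

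\subsection{Generic matrices}

\begin{fact}[Amitsur; see \cite{Row80}]\label{fact:amitsur}
The $\F$-algebra generated by $\X^{(k)}$ is a domain. Its ring of central fractions is a division ring $U_k\subseteq\M_k(\F(\X))$.
\end{fact}

Row and column operations over $U_k$ bring a matrix of rank $\rho$ over $U_k$ to the form $\diag(I_k,\ldots,I_k,0,\ldots,0)$, with $\rho$ identity blocks. Hence its rank over $\F(\X)$ is $\rho k$. In particular, for a square matrix $M$ over $\FA$,
\begin{equation}\label{eq:regular}
\text{the corank of }M(\X^{(k)})\text{ is a multiple of }k.
\end{equation}

The next fact is the universal property of the free skew field, applied to $U_k$.

\begin{fact}[Cohn \cite{Cohn95}]\label{fact:local}
For each $k$ there is a local ring $\Ok$ with $\FA\subseteq\Ok\subseteq\FS$ and a homomorphism $\varphi_k:\Ok\to U_k$ with $\varphi_k(x_i)=X_i$, whose kernel is the maximal ideal of $\Ok$.
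\end{fact}

Since $\Ok$ is local, a square matrix over $\Ok$ is invertible over $\Ok$ exactly when its image under $\varphi_k$ is invertible. Induction over the gates of a circuit now gives the following. A circuit is defined at $\X^{(k)}$ if and only if the input of each inverse gate is a unit of $\Ok$. In that case every gate computes an element $g\in\Ok$, and its value at $\X^{(k)}$ is $\varphi_k(g)$.

\subsection{Linear pencils}

A \emph{linear pencil} of size $N$ is a matrix $L=A_0+\sum_iA_ix_i$ with $A_i\in\M_N(\F)$. A \emph{linear pencil representation} of $\rr$ is an equation $\rr=c^tL^{-1}b$, with $L$ full and $b,c\in\F^N$.

\begin{fact}[Higman's linearization; see \cite{Cohn95}]\label{fact:higman}
For every square matrix $M$ over $\FA$ there is a linear pencil $L$ such that $L=U(M\oplus I)V$, where $U$ and $V$ are products of elementary unipotent matrices over $\FA$. In particular, $\Delta_k(L)=\Delta_k(M)$ for all $k$.
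\end{fact}

\begin{fact}[\cite{Cohn95,FR04}]\label{fact:hollow}
If a linear pencil $L$ of size $N$ is not full, then there are $U,V\in\mathrm{GL}_N(\F)$ such that $ULV$ has an $\alpha\times\beta$ block of zeros with $\alpha+\beta>N$.
\end{fact}

\subsection{Displays and degree}

The quantity $\mdeg$ is unchanged when rows or columns are permuted, or when zero rows and columns are added. We call the result of these operations a \emph{padded copy}. It does not increase on passing to a submatrix, and it is zero for constant matrices.

A minor of a sum of two matrices is a signed sum of products of a minor of the first with a minor of the second. Therefore
\begin{equation}\label{eq:subadd}
\mdeg(N+N')\leq\mdeg N+\mdeg N'.
\end{equation}
A matrix with $w$ rows whose entries are polynomials of degree at most $\delta$ has $\mdeg$ at most $w\delta$. So a polynomial $f$ of degree $\delta$, displayed by $(f)$, has degree at most $\delta$ in the sense of Definition~\ref{def:function}. A function $c^tL^{-1}b$ is displayed by $\left(\begin{smallmatrix}L&b\\-c^t&0\end{smallmatrix}\right)$. By \eqref{eq:subadd}, its degree is at most the size of $L$.

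If $N$ displays $\rr$, then $\rr$ is the Schur complement of $M$ in $N$. Hence $N$ is full exactly when $\rr\neq0$.

\begin{lemma}\label{lem:closure}
If $\rr_1,\rr_2$ have degrees at most $d_1,d_2$, then $\rr_1+\rr_2$ and $\rr_1\rr_2$ have degree at most $d_1+d_2$. If $\rr_1\neq0$, then $\rr_1^{-1}$ has degree at most $d_1$.
\end{lemma}

\begin{proof}
Let $N_i$ be a display of $\rr_i$ with blocks $M_i,b_i,c_i,e_i$, and let $u$ be the last unit column vector. Taking Schur complements shows that the sum, product and inverse are displayed, respectively, by
\[
\begin{pmatrix}M_1&0&b_1\\0&M_2&b_2\\c_1&c_2&e_1+e_2\end{pmatrix},\qquad
\begin{pmatrix}M_1&b_1&0&0\\0&-1&c_2&e_2\\0&0&M_2&b_2\\c_1&e_1&0&0\end{pmatrix},\qquad
\begin{pmatrix}N_1&-u\\u^t&0\end{pmatrix}.
\]
Each of these is the sum of a constant matrix and at most one padded copy of each $N_i$. The third involves only $N_1$. Now apply \eqref{eq:subadd}.
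\end{proof}

\begin{lemma}\label{lem:assemble}
Let $G=(g_{ij})$ be an $m\times m$ matrix whose entries have degree at most $d$. There is a matrix
\[
\mathbf{N}=\begin{pmatrix}\mathbf{M}&B\\C&E\end{pmatrix}
\]
over $\FA$ such that $\mathbf{M}$ is full, $G=E-C\mathbf{M}^{-1}B$, and $\mdeg\mathbf{N}\le m^2d$.
\end{lemma}

\begin{proof}
Choose displays $N_{ij}$ of the entries with $\mdeg N_{ij}\le d$ and blocks $M_{ij},b_{ij},c_{ij},e_{ij}$. Let $\mathbf{M}=\bigoplus_{i,j}M_{ij}$ and $E=(e_{ij})$. Place $b_{ij}$ in column $j$ of $B$, in the rows of $M_{ij}$. Place $c_{ij}$ in row $i$ of $C$, in the columns of $M_{ij}$. All other entries of $B$ and $C$ are zero.

The $(i,j)$ entry of $E-C\mathbf{M}^{-1}B$ is then $g_{ij}$. The matrix $\mathbf{N}$ is a sum of padded copies of the $m^2$ matrices $N_{ij}$, so \eqref{eq:subadd} gives the degree bound.
\end{proof}

Every entry that arises during Gaussian elimination on $G$ is displayed by a submatrix of $\mathbf{N}$. It therefore has degree at most $m^2d$. This justifies the last example in the list following Definition~\ref{def:function}.

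\section{Invertibility on Small Matrices}\label{sec:dimension}

\subsection{Removing one dimension}

\begin{lemma}\label{lem:descent}
Let $M$ be a square matrix over $\FA$ and let $k\geq1$. If $\Delta_{k+1}(M)$ contains a monomial of degree less than $k(k+1)$, then $\Delta_k(M)\neq0$.
\end{lemma}

\begin{proof}
Partition the entries of $\X^{(k+1)}$ into $k+1$ classes according to their row index. The given monomial has degree less than $k$ in one of these classes. The polynomial $\Delta_{k+1}(M)$ is invariant under simultaneous conjugation of the $X_i$ by a permutation matrix. So we may assume that this class is the last row.

Let $\X(t)$ be obtained from $\X^{(k+1)}$ by multiplying the last row of every $X_i$ by a new variable $t$. This multiplies each monomial by a power of $t$, so distinct monomials stay distinct. Hence $\det M(\X(t))$ is not divisible by $t^k$.

A square matrix over $\F(\X)[t]$ that has corank $c$ at $t=0$ has determinant divisible by $t^c$. Indeed, after row operations over $\F(\X)$, $c$ of its rows vanish at $t=0$. It follows that $M(\X(0))$ has corank less than $k$.

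Each matrix of $\X(0)$ has the form $\left(\begin{smallmatrix}X_i'&y_i\\0&0\end{smallmatrix}\right)$, where $\X'=(X_1',\ldots,X_n')$ is a generic $k\times k$ tuple. After a permutation of rows and columns,
\[
M(\X(0))=\begin{pmatrix}M(\X')&*\\0&M(0)\end{pmatrix}.
\]
A vector in the kernel of $M(\X')$, extended by zeros, lies in the kernel of this matrix. So $M(\X')$ has corank less than $k$. By \eqref{eq:regular} its corank is a multiple of $k$, and hence it is zero.
\end{proof}

\begin{corollary}\label{cor:degree}
Let $M$ be full. Suppose that every nonzero $\Delta_j(M)$ has degree at most $dj$. Then $\Delta_k(M)\ne0$ for all $k>d$.
\end{corollary}

\begin{proof}
Some $\Delta_j(M)$ is nonzero. Evaluating at direct sums shows that $\Delta_{\ell j}(M)\ne0$ for all $\ell\geq1$. So there are arbitrarily large dimensions in which $M$ is invertible.

If $k>d$ and $\Delta_{k+1}(M)\ne0$, then the degree of $\Delta_{k+1}(M)$ is at most $d(k+1)<k(k+1)$. Lemma~\ref{lem:descent} gives $\Delta_k(M)\neq0$. The claim follows by downward induction on $k$.
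\end{proof}

\subsection{From degree to order}

The order of vanishing of $\Delta_k(M)$ might increase as $k$ decreases. So it cannot be used directly in the induction above. The next lemma replaces $M$ by a pencil whose degree equals the order of $M$ at the origin.

\begin{lemma}\label{lem:leading}
Let $M$ be full. There are an integer $e\geq0$, a constant $\gamma\in\F\setminus\{0\}$ and a full linear pencil $\overline{L}$ such that the following hold for every $k$.
\begin{enumerate}
\item $\Delta_k(M)$ has no monomial of degree less than $ek$.
\item $\Delta_k(\overline{L})$ is $\gamma^k$ times the homogeneous part of $\Delta_k(M)$ of degree $ek$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{fact:higman}, we may assume that $M=A_0+\sum_iA_ix_i$ is a linear pencil, say of size $N$. Put $L_t=A_0+t\sum_iA_ix_i$. Let $R\subset\F(t)$ be the ring of rational functions with no pole at $t=0$.

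Call a pair $P,Q\in\mathrm{GL}_N(\F(t))$ \emph{admissible} if all coefficient matrices of the pencil $PL_tQ$ have entries in $R$. For such a pair, write $\det P\det Q=t^{-e}u(t)$, where $e$ is an integer and $u$ is a unit of $R$. Then
\begin{equation}\label{eq:scaled}
\det\bigl((PL_tQ)(\X^{(k)})\bigr)=t^{-ek}\,u(t)^k\,\Delta_k(M)(t\X^{(k)}).
\end{equation}
The left side has coefficients in $R$, so the first assertion holds for this $e$.

Let $\overline{L}$ be the pencil over $\F$ obtained from $PL_tQ$ by setting $t=0$. Setting $t=0$ in \eqref{eq:scaled} gives the second assertion, with $\gamma=u(0)$. It remains to choose the pair so that $\overline{L}$ is full.

The pair $(I,I)$ is admissible, with $e=0$. Since some $\Delta_k(M)$ is nonzero, the first assertion bounds $e$ from above. Choose an admissible pair with the largest $e$, and suppose that $\overline{L}$ is not full.

By Fact~\ref{fact:hollow}, after multiplying $P$ and $Q$ by constant invertible matrices, we may assume that $\overline{L}$ has an $\alpha\times\beta$ zero block with $\alpha+\beta>N$. The corresponding block of $PL_tQ$ is divisible by $t$. Divide the $\alpha$ rows of this block by $t$, and multiply the $N-\beta$ columns outside the block by $t$. All coefficients remain in $R$, so we obtain another admissible pair. Its exponent is $e+\alpha-(N-\beta)>e$, a contradiction.
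\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Let $k>\ord M$. By the definition of order, there are a point $a\in\F^n$ and a dimension $j$ such that $\Delta_j(M)$ is nonzero and has multiplicity less than $kj$ at $(a_1I,\ldots,a_nI)$. Replacing each $x_i$ by $x_i+a_i$ does not change which determinants are nonzero. So we may assume that $a=0$.

Take $e$ and $\overline{L}$ from Lemma~\ref{lem:leading}. The first assertion, applied in dimension $j$, gives $e<k$. By the second assertion, every nonzero $\Delta_\ell(\overline{L})$ is homogeneous of degree $e\ell$. Corollary~\ref{cor:degree} now gives $\Delta_k(\overline{L})\neq0$. This polynomial is a scalar multiple of a homogeneous part of $\Delta_k(M)$, so $\Delta_k(M)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:circuit}]
Let $\rr\neq0$ have order at most $\omega$, witnessed by a display $N$ with blocks $M,b,c,e$. By Theorem~\ref{thm:matrix}, both $M(\X^{(k)})$ and $N(\X^{(k)})$ are invertible.

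The first of these facts shows that $M$ is invertible over $\Ok$, so $\rr=e-cM^{-1}b$ lies in $\Ok$. The second shows that the Schur complement $\varphi_k(\rr)$ is invertible. Hence $\rr$ is a unit of $\Ok$.

A product of units is a unit, so every $\omega$-smooth function is a unit of $\Ok$. Both claims now follow from the discussion after Fact~\ref{fact:local}.
\end{proof}

\subsection{Optimality}

\begin{proposition}\label{prop:tight}
Let $k\geq1$.
\begin{enumerate}
\item There is a nonzero function of degree at most $2k$ that vanishes on all $k\times k$ matrices.
\item There is a rational circuit in two variables, of size $O(k^3)$ and with every gate of degree $O(k^2)$, that computes a nonzero function but takes no invertible value on $k\times k$ matrices.
\end{enumerate}
\end{proposition}

\begin{proof}
For the first part, take the standard polynomial of degree $2k$ \cite{AL50}.

For the second part, let $W$ be the matrix with entries $W_{ij}=x^jy^i$ for $0\le i,j\le k$. Choose $\ell>k$ not divisible by the characteristic, and a primitive $\ell$-th root of unity $q$ in the algebraic closure of $\F$. The $\ell\times\ell$ clock and shift matrices are invertible and can be ordered so that $yx=qxy$. At this point,
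\[
W=\diag(y^i)\cdot(q^{-ij}I)_{i,j}\cdot\diag(x^j).
\]
The middle factor is a Vandermonde matrix with distinct nodes. Hence every leading principal submatrix of $W$ is full.

Gaussian elimination without pivoting therefore gives a rational circuit of size $O(k^3)$, and its last pivot is nonzero. Take that pivot as the output. The entries arising in the elimination are displayed by submatrices of $W$, and $\mdeg W\leq 2k(k+1)$. By Lemma~\ref{lem:closure}, every gate has degree $O(k^2)$.

Suppose the circuit had an invertible value at a pair of $k\times k$ matrices. Then all pivots would be invertible there, and so would $W$. But let $\sum_jz_jx^j=0$ be the Cayley--Hamilton equation of the first matrix, with $z_k=1$. The block column $(z_jI)_j$ is nonzero and lies in the kernel of $W$, a contradiction.
\end{proof}

\section{Identity Testing and Rank Computation}\label{sec:algorithms}

Fix a circuit $C$ of size $s$ and a dimension $k$. To each gate we attach a pair $(P,q)$, where $P$ is a $k\times k$ matrix of polynomials in the entries of $\X^{(k)}$ and $q$ is a polynomial. A variable $x_i$ receives $(X_i,1)$, and a constant $\lambda$ receives $(\lambda I,1)$. Sum, product and inverse gates receive, respectively,
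\[
(q_2P_1+q_1P_2,\;q_1q_2),\qquad(P_1P_2,\;q_1q_2),\qquad(q_1\adj P_1,\;\det P_1).
\]
By induction, $C$ is defined at a tuple $\underline{z}$ over an extension field of $\F$ exactly when all the polynomials $q$ are nonzero at $\underline{z}$. The value of each gate is then $P(\underline{z})/q(\underline{z})$. Each step multiplies the largest degree by at most $k+1$, so all these polynomials have degree at most $(k+1)^s$.

\begin{proof}[Proof of Theorem~\ref{thm:rit}]
Let $k=\lfloor\omega\rfloor+1$. By Theorem~\ref{thm:circuit}, all the polynomials $q$ are nonzero. Let $P_{\rm out}$ be the matrix attached to the output gate. If the output is zero, then $P_{\rm out}=0$. Otherwise $\det P_{\rm out}\neq0$, again by Theorem~\ref{thm:circuit}.

Choose the entries of a tuple $\underline{z}$ independently and uniformly from a subset of $\F$ with at least $3(s+1)(k+1)^{s+1}$ elements. Report ``nonzero'' if $C$ is defined at $\underline{z}$ and has a nonzero value there. A zero output is never reported as nonzero.

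For a nonzero output, consider the product of $\det P_{\rm out}$ with all the polynomials $q$. It is nonzero and has degree at most $(s+1)(k+1)^{s+1}$. By the Schwartz--Zippel lemma \cite{Sch80}, it vanishes at $\underline{z}$ with probability at most $1/3$. The evaluation takes $O(sk^3)$ field operations, and each entry of $\underline{z}$ needs $O(s\log(k+1))$ random bits.

Determinants and adjugates have division-free circuits of polynomial size \cite{Ber84}. So a commutative division-free circuit for $\det P_{\rm out}$ can be constructed in $\poly(s,k)$ time. This polynomial is zero exactly when the output of $C$ is zero. Over $\Q$, identity testing of such circuits is in $\mathsf{coRP}$ \cite{IM83}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $\rho=\ncrank(G)$ and $k>m^2d$. The circuits are $d$-smooth, so they are defined at $\X^{(k)}$ by Theorem~\ref{thm:circuit}. Thus $G$ is a matrix over $\Ok$, and $G(\X^{(k)})=\varphi_k(G)$.

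If a square submatrix of $\varphi_k(G)$ is invertible over $U_k$, then the same submatrix of $G$ is invertible over $\Ok$, and hence over $\FS$. Therefore $\rank G(\X^{(k)})\le\rho k$.

For the other inequality, let $G'$ be an invertible $\rho\times\rho$ submatrix of $G$. Take $\mathbf{N}$ and $\mathbf{M}$ from Lemma~\ref{lem:assemble}. Let $\mathbf{N}'$ be the submatrix of $\mathbf{N}$ obtained by bordering $\mathbf{M}$ with the rows and columns of $G'$. The Schur complement of $\mathbf{M}$ in $\mathbf{N}'$ is $G'$, so $\mathbf{N}'$ is full.

Both $\mathbf{M}$ and $\mathbf{N}'$ have $\mdeg$ at most $m^2d$. By Theorem~\ref{thm:matrix}, both are invertible at $\X^{(k)}$. Hence so is $G'$, and $\rank G(\X^{(k)})\geq\rho k$.

For the algorithm, take $k=\lfloor m^2d\rfloor+1$. Multiply a nonzero $\rho k\times\rho k$ minor of $G(\X^{(k)})$ by enough of the polynomials $q$ to clear its denominators, including each $q$ at least once. This gives a nonzero polynomial of degree $2^{\poly(m,s,d)}$. A tuple with entries drawn from a set three times that large avoids its zeros with probability at least $2/3$. At such a tuple $G$ is defined and has rank $\rho k$. The algorithm outputs the tuple and the rank divided by $k$.
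\end{proof}

\section{Elimination of Divisions}\label{sec:division}

\begin{proof}[Proof of Theorem~\ref{thm:division}]
Let $C$ be the circuit and let $k=\lfloor\omega\rfloor+1$. By Theorem~\ref{thm:circuit}, $C$ is defined at $\X^{(k)}$. Since $\F$ is infinite, it is defined at some $\underline{p}\in\M_k(\F)^n$.

Work in the ring $\M_k(\FA)[[t]]$, where $t$ is central, and substitute
\[
x_i\longmapsto z_i=p_i+t\,(x_iI-p_i).
\]
By induction, each gate $g$ evaluates to a series $\sum_jg_jt^j$ whose constant term is $g(\underline{p})\in\M_k(\F)$. At an inverse gate this constant term is invertible, so the inverse series exists.

We first check that the output series is $f(\underline{z})$. Take any $\ell$ and any $\underline{a}\in\M_\ell(\F)^n$. Substituting $a_i$ for $x_i$ in the coefficients gives a ring homomorphism
\[
\M_k(\FA)[[t]]\longrightarrow\M_{k\ell}(\F[[t]]).
\]
It sends $\underline{z}$ to a tuple over the field $\F((t))$ at which $C$ is defined. In particular, $C$ is defined at $\X^{(k\ell)}$, and there its value is $f(\X^{(k\ell)})$. Specializing, $C$ and $f$ agree at the image of $\underline{z}$.

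So every entry of every coefficient of $C(\underline{z})-f(\underline{z})$ is an element of $\FA$ that vanishes on all matrix tuples. Such an element is zero. This proves that $C(\underline{z})=f(\underline{z})$.

The series $f(\underline{z})$ is a polynomial in $t$ of degree at most $d$, and its value at $t=1$ is $f(\underline{x})\,I$. Hence $f$ is the $(1,1)$ entry of the sum of the first $d+1$ coefficients of the output series.

It remains to compute the coefficients $g_0,\ldots,g_d$ of every gate without division. For gates with inputs $u$ and $v$, and for $0\le j\le d$, we have
\[
(u+v)_j=u_j+v_j,\qquad (uv)_j=\sum_{i=0}^ju_iv_{j-i}.
\]
For an inverse gate $g=u^{-1}$, the coefficient $g_0=u_0^{-1}$ is a matrix of constants, and
\[
g_j=-g_0\sum_{i=1}^ju_i\,g_{j-i}\qquad(1\le j\le d).
\]
Each gate of $C$ thus needs $O(d^2)$ additions and multiplications of $k\times k$ matrices over $\FA$. The resulting division-free circuit has size $O(sd^2k^3)$.
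\end{proof}

\section{Linear Pencils and r-Skewed Circuits}\label{sec:pencil}

\begin{proof}[Proof of Theorem~\ref{thm:pencil}]
For the first claim, remove all gates that compute zero. (If the output is zero there is nothing to prove.) Suppose that a gate $u$ has already been expressed as a rational r-skewed circuit. Then $u^{-1}$ is obtained at the next level from the ABP $f(y)=y$. At the level after that, $u=(u^{-1})^{-1}$ is available as an input.

A sum or product of two earlier gates is therefore obtained from the ABP $y_1+y_2$ or $y_1y_2$. Since subcircuits may be shared, each gate costs $O(1)$ new gates.

For the second claim, let $\rr_0=x$ and $\rr_{i+1}=f(\rr_i^{-1})$, where $f(y)=y\cdot y$. Each level has a single inverted subcircuit, so the circuit is inversely disjoint. It has size $O(s)$ and computes $\rr_s=x^{(-2)^s}$.

Suppose that $\rr_s=c^tL^{-1}b$ for a full pencil $L$ of size $w$. Let $N$ be the corresponding display, so that $\mdeg N\le w$. Choose $k$ with $\Delta_k(L)\neq0$. The Schur complement formula gives
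\[
\frac{\Delta_k(N)}{\Delta_k(L)}=\det\varphi_k(\rr_s)=(\det X)^{(-2)^s}.
\]
One of the two polynomials on the left must have degree at least $2^sk$. Both have degree at most $wk$, so $w\geq2^s$.
\end{proof}

\section{Future Directions}\label{sec:open}

\begin{itemize}
\item The main question is whether every rational circuit of size $s$ is defined on matrices of dimension $\poly(s)$. By the proofs in Sections~\ref{sec:algorithms} and~\ref{sec:division}, this would remove the smoothness hypothesis from Theorems~\ref{thm:rit} and~\ref{thm:division}. Theorem~\ref{thm:circuit} shows that a counterexample must invert a function that is not a product of functions of polynomial order.

\item The least order of a full matrix that is singular on all $k\times k$ matrices lies between $k$ and $2k$. Is it exactly $2k$? That would be the precise analogue of the Amitsur--Levitzki theorem for the free skew field.

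\item Our algorithms are randomized. Can the descent of Lemma~\ref{lem:descent} be carried out deterministically, given an identity test for division-free noncommutative circuits?

\item Theorem~\ref{thm:division} produces a circuit even when it starts from a formula. Can divisions be removed from noncommutative \emph{formulas} at polynomial cost?
\end{itemize}

\end{document}
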